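\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{notation}[prop]{Notation}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Brnr}{\mathrm{Br}_{\mathrm{nr}}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\cores}{\mathrm{cor}}

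\title{Twisted complexes and strong Massey vanishing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A field has the strong Massey vanishing property at a prime $p$ if every Massey product of mod $p$ characters of its absolute Galois group vanishes as soon as the cup products of neighbouring characters do. Min\'a\v{c} and T\^an asked whether fields have this property. We settle the question for each finitely generated field of characteristic zero and each prime. The property holds exactly for number fields without a primitive $p$-th root of unity when $p$ is odd, and exactly for number fields with a primitive eighth root of unity when $p=2$. It also fails for every function field of dimension at least two in characteristic zero, for instance for $\CC(X,Y)$. The proofs view a Massey product as the problem of completing a twisted complex from its first differential. For these fields the answer is decided at the third differential.
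\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Massey products record information in a differential graded algebra which is lost on passing to cohomology. Their study for the mod $p$ cochains of an absolute Galois group $G_F$ was prompted by Hopkins and Wickelgren~\cite{HoW15}, who asked whether these cochain algebras are formal. Min\'a\v{c} and T\^an~\cite{MT17a} conjectured that a Massey product $\langle\chi_1,\dots,\chi_n\rangle$ of characters of $G_F$, with $n\geq 3$, vanishes whenever it is defined. Harpaz and Wittenberg~\cite{HW23} proved this for all number fields.

Knowing that a product is defined is itself a strong hypothesis. The obvious necessary condition is that $\chi_i\cup\chi_{i+1}=0$ for all $i$. Min\'a\v{c} and T\^an asked whether this condition alone forces the product to vanish~\cite[Question 4.2]{MT17b}. This is known as \emph{strong Massey vanishing}. It holds for local fields~\cite{MT17b} and for fields of virtual cohomological dimension at most one~\cite{PSz18}. Maire, Min\'a\v{c}, Ramakrishna and T\^an~\cite{MMRT} proved it for number fields which do not contain a primitive $p$-th root of unity $\zeta_p$, a hypothesis which excludes $p=2$. P\'al and Quick~\cite{PQ26} have since shown that the cochain algebras of those number fields are nevertheless not formal.

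In the other direction, Harpaz and Wittenberg found that $\langle 34,2,17,34\rangle$ is a counterexample over $\QQ$ for $p=2$~\cite[Example A.15]{GMT18}. Merkurjev and Scavia studied products of this shape over general fields~\cite{MS22}, and then gave the first counterexamples for odd $p$~\cite{MS23}. The latter live over function fields of certain varieties of dimension $p+1$. To our knowledge, the question has remained undecided for every number field containing $\zeta_p$ with $p$ odd, and no number field was known to have the property at $p=2$.

\medskip

Here we answer the question for all finitely generated fields $F$ of characteristic zero (Theorem~\ref{main}). The answer is as follows, with $n$ the length of the counterexample that we construct.
\begin{center}
\begin{tabular}{llll}
$F$ & $p$ & strong Massey vanishing & \\ \hline
number field, $\zeta_p\notin F$ & odd & holds & \cite{MMRT}\\
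number field, $\zeta_p\in F$ & odd & fails, $n=6$ & Theorem~\ref{odd}\\
number field, $\zeta_8\notin F$ & $2$ & fails, $n=4$ & Theorem~\ref{two}\\
number field, $\zeta_8\in F$ & $2$ & holds & Theorem~\ref{positive}\\
transcendental over $\QQ$ & any & fails, $n=4$ & Theorem~\ref{functionfields}
\end{tabular}
\end{center}
Thus roots of unity destroy the property at odd primes and restore it at the prime $2$.

Our point of view has a parallel in the work of Cirici, Egas Santander, Livernet and Whitehouse~\cite{CELW18} on derived $A_\infty$-algebras. They identify split filtered complexes with twisted complexes, that is, with sequences of operators $d_0,d_1,d_2,\dots$, and pass between the two descriptions to study a filtered object one stage at a time. For the complexes that we need, the identification comes down to Dwyer's theorem~\cite{Dwy75}. The characters $\chi_i$ prescribe $d_1$, the vanishing of the cup products says that $d_2$ exists, and the Massey product vanishes when all the $d_m$ exist. All our invariants are written in terms of $d_1$ and $d_2$. The filtered description is then used to supply the remaining operators.

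We begin with the counterexamples over number fields, which are elementary. The existence of $d_3$ restricts the ramification of $d_2$, and this contradicts a reciprocity law. The underlying invariants are a triple symbol in the sense of R\'edei~\cite{Red39} for odd $p$, and quartic residue symbols of the kind studied by Scholz~\cite{Sch34} for $p=2$.

The longest part of the paper concerns number fields containing $\zeta_8$. As in~\cite{HW23}, we use the theorem of~\cite{HW20} to reduce to the Brauer--Manin obstruction on a splitting variety. In~\cite{HW23} this obstruction is controlled by means of a global defining system, which we do not have. Instead we show that, for every $n$, it is generated by explicit classes which involve at most three independent characters (Proposition~\ref{brauer}). We then construct at each place a twisted complex on which all these classes vanish (Proposition~\ref{local}).

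For function fields the obstruction is the monodromy of $d_2$ around a cycle of curves on a surface. Such cycles were used by Colliot-Th\'el\`ene, Parimala and Suresh~\cite{CPS16} to obstruct local-global principles for tori. We find, for example, that
\[\langle 1-X,\ 1-X,\ X,\ Y^p-X\rangle\]
is not defined over $\CC(X,Y)$, for any $p$. It follows that a function field over $\CC$ has formal Galois cochains only in dimension at most one (Corollary~\ref{formal}). We make no claim about global fields of positive characteristic, to which the theorem of~\cite{HW20} does not apply.

\medskip

Section~\ref{sec:prelim} sets up the twisted complexes and recalls some facts on local fields. Section~\ref{sec:counter} contains the counterexamples over number fields, and Section~\ref{sec:positive} the vanishing theorem at the prime $2$. Function fields are treated in Section~\ref{sec:function}, which ends with the classification.

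\section{Preliminaries}\label{sec:prelim}

\begin{notation}
We fix a prime $p$, and all fields have characteristic different from $p$. Cochains on a profinite group $G$ are continuous and normalized, with coefficients in $\FF_p$ unless we say otherwise. Their differential is $\partial$. A \emph{character} is an element of $H^1(G)=\Hom(G,\FF_p)$. When a field $F$ contains $\zeta_p$, we identify $\mu_p$ with $\FF_p$ and write $(f)$ for the Kummer character of $f\in F^\times$.

Let $U$ be the group of upper unitriangular matrices of size $n+1$ over $\FF_p$, and let $E_{ij}$ be the matrix units. The subgroup $U_m$ consists of the matrices whose $(i,j)$ entry vanishes for $0<j-i<m$. Thus $U/U_2=\FF_p^n$, and $U_2/U_4$ is the abelianization of $U_2$ and has exponent $p$.
\end{notation}

\subsection{Twisted complexes and split filtered modules}

Let $\chi=(\chi_1,\dots,\chi_n)$ be a sequence of characters of $G$.

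\begin{defi}
An \emph{$r$-th stage} for $\chi$ is a family of $1$-cochains $u_{ij}$, for $1\leq i<j\leq n+1$ and $j-i\leq r$, such that
\begin{equation}\label{MC}
u_{i,i+1}=\chi_i\qquad\text{and}\qquad \partial u_{ij}+\sum_{i<l<j}u_{il}\cup u_{lj}=0.
\end{equation}
An $n$-th stage is called a \emph{completion} of $\chi$.
\end{defi}

Let $V$ have basis $e_1,\dots,e_{n+1}$, and filter it by $V_j=\langle e_1,\dots,e_j\rangle$. On $C^*(G)\otimes V$, set
\[d_0=\partial\otimes 1\qquad\text{and}\qquad d_m(f\otimes e_j)=(u_{j-m,j}\cup f)\otimes e_{j-m}.\]
The equations~\eqref{MC} say that $\sum_{i+j=m}d_id_j=0$ for $m\leq r$. So, up to the sign convention, a completion is a twisted complex in the sense of~\cite{CELW18} with prescribed $d_0$ and $d_1$. The split filtered complex attached to it by~\cite[Theorem 3.8]{CELW18} is $C^*(G,V)$, for the following action of $G$ on $V$.

\begin{prop}\cite{Dwy75}\label{dwyer}
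The formula $\rho=1+\sum u_{ij}E_{ij}$ gives a bijection between $r$-th stages for $\chi$ and continuous homomorphisms $\rho:G\to U/U_{r+1}$ lifting $\chi$.
\end{prop}
\begin{proof}
The $(i,j)$ entry of $\rho(gh)=\rho(g)\rho(h)$ is the second equation in~\eqref{MC}.
\end{proof}

The Massey product $\langle\chi_1,\dots,\chi_n\rangle$ is \emph{defined} when $\chi$ has an $(n-1)$-st stage, and it \emph{vanishes} when $\chi$ has a completion. A second stage exists if and only if $\chi_i\cup\chi_{i+1}=0$ in $H^2(G)$ for all $i$.

\begin{defi}
A field $F$ satisfies \emph{strong Massey vanishing} at $p$ if every sequence of characters of $G_F$ which has a second stage has a completion.
\end{defi}

We write $x_i=u_{i,i+2}$ and $y_i=u_{i,i+3}$ for the components of $d_2$ and $d_3$, and also for the corresponding coordinate functions on $U$. The equations for a third stage are
\begin{align}
\partial x_i&=-\chi_i\cup\chi_{i+1},\tag{$A_i$}\\
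\partial y_i&=-\chi_i\cup x_{i+1}-x_i\cup\chi_{i+2}.\tag{$B_i$}
\end{align}

\begin{lem}\label{identities}
Let $\rho$ be a third stage for $\chi$ and let $g,h\in G$.
\begin{enumerate}
\item We have $x_i(hgh^{-1})=x_i(g)+\chi_i(h)\chi_{i+1}(g)-\chi_i(g)\chi_{i+1}(h)$.
\item If $\chi(g)=0$ and $\rho(g)$ commutes with $\rho(h)$, then $\chi_i(h)\,x_{i+1}(g)=x_i(g)\,\chi_{i+2}(h)$ for all $i$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), compare the $(i,i+2)$ entries of $\rho(hgh^{-1})\rho(h)$ and $\rho(h)\rho(g)$. For (2), compare the $(i,i+3)$ entries of $\rho(h)\rho(g)$ and $\rho(g)\rho(h)$.
\end{proof}

\begin{rmk}
Conjugation by an element of $U$ is a non-strict isomorphism of twisted complexes. Part (1) says that it preserves $d_1$ but moves $d_2$. This is the source of the obstruction in Section~\ref{sec:function}.
\end{rmk}

\subsection{Local fields}

Let $k_v$ be a completion of a number field at a finite place, with $\zeta_p\in k_v$, and write $G_v$ for its absolute Galois group. We use local duality and the reciprocity law for Brauer groups freely; see~\cite{NSW08}. In particular, the cup product is a perfect pairing on $H^1(G_v)$.

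If $v\nmid p$, the maximal pro-$p$ quotient of $G_v$ is presented by a generator $\sigma$ of inertia and a Frobenius element $\phi$, with the relation $\phi\sigma\phi^{-1}=\sigma^q$. Here $q\equiv 1\bmod p$ is the order of the residue field. Let $z$ and $\beta$ be $1$-cocycles with values in an unramified $\FF_p$-module and in its dual, with $\beta$ unramified. Then
\begin{equation}\label{tame}
z\cup\beta=0\quad\Longleftrightarrow\quad\langle z(\sigma),\beta(\phi)\rangle=0.
\end{equation}
If $\chi$ is unramified at $v\nmid p$ and $\rho$ is a third stage, then $\rho(\sigma)\in U_2/U_4$ has order dividing $p$, so it commutes with $\rho(\phi)$. Hence
\begin{equation}\label{ram}
\chi_i(\phi)\,x_{i+1}(\sigma)=x_i(\sigma)\,\chi_{i+2}(\phi)\qquad\text{for all }i.
\end{equation}

The next lemma refines the local vanishing theorem of~\cite{MT17b} by keeping track of $d_2$.

\begin{lem}\label{extend}
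Suppose given a third stage for a sequence $\chi$ of characters of $G_v$, such that $x_i=0$ whenever $\chi_i=0$ or $\chi_{i+1}=0$. Then $\chi$ has a completion with the same cochains $x_i$.
\end{lem}
\begin{proof}
If some $\chi_j$ is zero, we treat the two sides of it separately and take the block diagonal sum. So assume that no $\chi_j$ is zero. We argue by induction on $n$, the cases $n\leq 3$ being trivial.

A completion of $(\chi_1,\dots,\chi_{n-1})$ with the given $x_i$ makes $V_n$ a $G_v$-module. By $(A_{n-1})$, the cochain $x_{n-1}e_{n-1}+\chi_ne_n$ is a cocycle with values in $V_n/V_{n-2}$. We must lift it to a cocycle with values in $V_n$, which will be the last column of $\rho$. The obstruction lies in $H^2(G_v,V_{n-2})$. By $(B_{n-2})$, its image in $H^2(G_v,V_{n-2}/V_{n-3})$ is zero.

By local duality, the map between these groups is injective if every invariant linear form $l$ on $V_{n-2}$ kills $V_{n-3}$. Suppose that the least $j$ with $l(e_j)\neq 0$ is smaller than $n-2$. Then $l(ge_{j+1}-e_{j+1})=\chi_j(g)l(e_j)$ is non-zero for some $g$, so $l$ is not invariant.
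\end{proof}

\section{Obstructions over number fields}\label{sec:counter}

In this section $k$ is a number field. We construct sequences which have a second stage but no third stage. In each case a third stage would produce a Brauer class with exactly one non-zero local invariant.

\begin{lem}\label{prime}
Let $S$ be a finite set of places of $k$, let $M/k$ be a finite Galois extension, and let $g$ lie in the commutator subgroup of $\Gal(M/k)$. There is a principal prime $\qq=(\pi)$ outside $S$, unramified in $M$ and with Frobenius class that of $g$, such that $\pi$ is a $p$-th power at every place of $S$.
\end{lem}
\begin{proof}
Let $R$ be the ray class field of a sufficiently divisible modulus supported on $S$. Lift $g$ to the commutator subgroup of $\Gal(MR/k)$, which acts trivially on $R$, and apply Chebotarev's theorem.
\end{proof}

\subsection{Odd primes}

\begin{teo}\label{odd}
Let $p$ be odd and suppose that $\zeta_p\in k$. There are characters $a,b,c$ of $G_k$ such that $(a,b,c,c,b,a)$ has a second stage but no third stage.
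\end{teo}
\begin{proof}
Choose $e\in k$ such that $e$ has valuation one at some prime and $1-e$ has valuation one at another. Then $a=(e)$ and $b=(1-e)$ are independent and $a\cup b=0$. Choose a cochain $z_0$ with $\partial z_0=-a\cup b$. The triple $(a,b,z_0)$ defines a surjection from $G_k$ onto the Heisenberg group of order $p^3$. Let $M/k$ be the corresponding extension. Let $S$ consist of the infinite places, the places above $p$ and the places ramified in $M$.

Apply Lemma~\ref{prime} to a non-trivial commutator, and put $c=(\pi)$. At places of $S$ the character $c$ is zero. At $\qq$ the characters $a$ and $b$ are zero, while $z_0$ is a non-zero unramified character. At the other places $a$, $b$ and $c$ are unramified. So $b\cup c$ vanishes locally, hence globally. As $p$ is odd, $c\cup c=0$. Thus a second stage exists.

Suppose that there is a third stage. We have $\partial x_1=-a\cup b$ and $\partial x_5=-b\cup a$, and the pointwise product $ab$ satisfies $\partial(ab)=-a\cup b-b\cup a$. Therefore
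\[z=\tfrac12(x_1-x_5+ab)\]
satisfies $\partial z=-a\cup b$, and $\psi=z-z_0$ is a character. We compute the local invariants of $\psi\cup c$. They are zero on $S$.

Let $v\notin S\cup\{\qq\}$. If $c(\phi)=0$ the invariant is zero. Otherwise, evaluating $a,b,c$ at $\phi$ and the $x_i$ at $\sigma$, the relations~\eqref{ram} read
\[ax_2=x_1c,\qquad bx_3=x_2c,\qquad cx_4=x_3b,\qquad cx_5=x_4a.\]
The middle two give $x_2=x_4$, and then the outer two give $x_1=x_5$. So $\psi$ is unramified at $v$ and the invariant is again zero.

At $\qq$, the cochains $x_1$ and $x_5$ are characters. The equations $(B_1)$ and $(B_4)$ give $x_1\cup c=0$ and $c\cup x_5=0$. Hence $\psi\cup c=-z_0\cup c$, which is non-zero by~\eqref{tame}. This contradicts reciprocity.
\end{proof}

\subsection{The prime $2$}

Let $p=2$, and suppose given a third stage for a sequence $(a,a,b,b)$. Representing $\FF_2$ by $\{0,1\}$, the equations $(A_1)$ and $(A_3)$ say that
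\[\tilde a=a+2x_1\qquad\text{and}\qquad\tilde b=b+2x_3\]
are homomorphisms $G_k\to\ZZ/4$. We record three local consequences of the remaining equations.
\begin{enumerate}[(i)]
\item If $a=0$ at $v$, then $\tilde a=2x_1$ and $x_1\cup b=0$ at $v$. This is $(B_1)$.
\item If $b=0$ at $v$, then $\tilde b=2x_3$ and $a\cup x_3=0$ at $v$. This is $(B_2)$.
\item If $a$ and $b$ are unramified at a finite place $v\nmid2$, then $x_1(\sigma)b(\phi)=a(\phi)x_3(\sigma)$.
\end{enumerate}
For (iii), the relations~\eqref{ram} read $ax_2=x_1b$ and $ax_3=x_2b$. If $a(\phi)=b(\phi)=1$ they give $x_1=x_3$, and otherwise they make both sides of (iii) zero. Note also that, in the situation of (iii), $\tilde a$ is the sum of an unramified homomorphism and twice a character taking the value $x_1(\sigma)$ at $\sigma$. The same holds for $\tilde b$ and $x_3$.

\begin{teo}\label{two}
Let $p=2$ and suppose that $\zeta_8\notin k$. There are characters $a,b$ of $G_k$ such that $(a,a,b,b)$ has a second stage but no third stage.
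\end{teo}
\begin{proof}
We write $i=\sqrt{-1}$ and distinguish two cases.

\emph{Suppose that $i\notin k$.} Let $\ell\equiv1\bmod 4$ be a rational prime unramified in $k$, and put $b=(\ell)$. The extension $k(\zeta_\ell)/k$ provides a lift $\tilde b_0:G_k\to\ZZ/4$ of $b$, so $b\cup b=0$. The extension $k(i,\ell^{1/4})/k$ is dihedral of order eight. Let $S$ be the set of places above $2$, $\ell$ and $\infty$. Apply Lemma~\ref{prime} to $k(i,\ell^{1/4},\zeta_\ell)$ and a commutator which moves $\ell^{1/4}$, and put $a=(\pi)$. At $\qq$, the element $-1$ is a square, $\tilde b_0$ is zero, and $\ell$ is a square but not a fourth power. So $a\cup b$ and $a\cup a=a\cup(-1)$ vanish at every place, and a second stage exists.

Given a third stage, write $\tilde b-\tilde b_0=2\psi$ with $\psi$ a character. Let $[\ell]\in H^1(G_k,\mu_4)$ be the Kummer class, and consider
\[\tilde a\cup[\ell]+a\cup\psi\in\Br(k).\]
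On $S$ this class is zero by (i). At $v\notin S\cup\{\qq\}$, its invariant is $\frac12\bigl(x_1(\sigma)b(\phi)+a(\phi)x_3(\sigma)\bigr)$, which is zero by (iii). At $\qq$ we have $\psi=x_3$, so the second term is zero by (ii). The first term is $a\cup(\sqrt{\ell})$, which is non-zero. This contradicts reciprocity.

\emph{Suppose that $i\in k$.} Then $i$ is not a square in $k$, so there is a finite place $v_0\nmid 2$ at which it is not a square. Choose $e\in k$ with $v_0(e)=1$. Let $S$ consist of the places above $2$ and $\infty$ and those at which $e$ is not a unit. By Dirichlet's theorem for ray classes, there is $e'\in k^\times$ with the following properties: $e'/e$ is a square at $v_0$; $e'$ is a square at the other places of $S$; and $e'$ is a unit outside $S$, except at one prime $\qq$ where it has valuation one.

Put $a=(e')$ and $b=(e)$. Squares of characters vanish, as $-1$ is a square. The class $a\cup b$ vanishes away from $\qq$, hence also at $\qq$. So a second stage exists, and $b=0$ at $\qq$.

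Given a third stage $\rho$, identify $\ZZ/4$ with $\mu_4$ and consider $\tilde a\cup\tilde b\in\Br(k)$. By (i), (ii) and (iii), it is zero at every place other than $v_0$. At $v_0$ we have $a=b$ and $a(\sigma)=1$, and we choose $\phi$ with $a(\phi)=0$. Since $U/U_4$ has exponent four and $q\equiv 1\bmod 4$, the elements $\rho(\sigma)$ and $\rho(\phi)$ commute. Lemma~\ref{identities}(2), with $g=\phi$ and $h=\sigma$, gives $x_1(\phi)=x_3(\phi)$. It follows that $\tilde b=\pm\tilde a$ at $v_0$. Now $\tilde a$ is the quartic Kummer class of an element $f$ of odd valuation, and the Hilbert symbols satisfy
\[(f,f)_4=(f,-1)_4=(f,i)_2\neq 1.\]
So the invariant at $v_0$ is non-zero, which contradicts reciprocity.
\end{proof}

\section{Number fields containing the eighth roots of unity}\label{sec:positive}

Throughout this section $p=2$ and $n\geq 3$. We prove strong Massey vanishing for number fields containing $\zeta_8$. We first study certain linear relations between the triple cup products $\chi_i\cup\chi_{i+1}\cup\chi_{i+2}$. We then construct local completions adapted to these relations, and finally show that the relations account for the whole Brauer--Manin obstruction. We identify $\FF_2$ with $\mu_2\subset\mu_4\subset\mu_8$ and write all coefficient groups additively.

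\subsection{Admissible vectors}

Let $\chi$ be a sequence of characters of a profinite group $G$, and put $\chi_0=\chi_{n+1}=0$. A \emph{run} of $g\in G$ is a maximal interval of indices $i$ with $\chi_i(g)=1$.

\begin{defi}
A vector $\lambda=(\lambda_1,\dots,\lambda_{n-2})\in\FF_2^{n-2}$ is \emph{admissible} if $\sum_{i=s}^{t-2}\lambda_i=0$ for every run $[s,t]$ of every $g\in G$.
\end{defi}

Admissible vectors form a vector space. Put $\lambda_i=0$ for $i>n-2$, and consider the functions
\[P_m(g)=\sum_{i\leq m}\lambda_i\,\chi_i(g)\chi_{i+1}(g)\chi_{i+2}(g),\qquad 0\leq m\leq n.\]
If $\chi_{m+1}(g)=0$, then $P_m(g)$ is the total of the sums in the definition over the runs of $g$ to the left of $m+1$. So $\lambda$ is admissible if and only if
\begin{equation}\label{partial}
\chi_{m+1}(g)=0\ \Longrightarrow\ P_m(g)=0\qquad\text{for all $g$ and $m$.}
\end{equation}
In particular $P_{n-2}=P_n=0$.

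For an interval $J=[s,t]\subset[1,n-2]$, let $W_J\subset H^1(G)$ be the span of $\chi_s,\dots,\chi_{t+2}$. Let $A_J$ be its dual, a quotient of $G$. We call $J$ \emph{short} if $\dim W_J\leq3$.

\begin{lem}\label{decompose}
Every admissible vector is a sum of admissible vectors supported in short intervals.
\end{lem}
\begin{proof}
Let $s$ be the least index with $\lambda_s=1$, and let $t\geq s$ be the least index with $P_t=0$. By~\eqref{partial}, the restriction of $\lambda$ to $[s,t]$ is admissible. Subtracting it and repeating, we see that it suffices to show that $[s,t]$ is short.

We show by induction that $\chi_{m+3}$ lies in $W=\langle\chi_s,\chi_{s+1},\chi_{s+2}\rangle$ for $s\leq m<t$. The function $P_m$ is non-zero, and by the inductive hypothesis it is constant on cosets of the common kernel $N$ of $W$. If $\chi_{m+3}(g)=0$, then $P_m(g)=P_{m+2}(g)=0$. Hence $\chi_{m+3}$ takes the value $1$ on a whole coset of $N$. So it vanishes on $N$, and lies in $W$.
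\end{proof}

Let $\lambda$ be admissible and supported in $J=[s,t]$. Put
\[\theta_i=\chi_i\cup\chi_{i+1}\cup\chi_{i+2}\qquad\text{and}\qquad\theta_\lambda=\sum_i\lambda_i\theta_i\in Z^3(A_J,\FF_2).\]
A subgroup $\Pi\subset A_J$ is \emph{flat} if $\chi_i\wedge\chi_{i+1}$ vanishes on $\Pi$ for $s\leq i\leq t+1$. A \emph{primitive} of $\lambda$ is a cochain $\kappa\in C^2(A_J,\mu_4)$ with $\partial\kappa=\theta_\lambda$. It is \emph{symmetric on} $\Pi$ if $\kappa(g,h)=\kappa(h,g)$ for all $g,h\in\Pi$. This is automatic when $\dim\Pi\leq1$.

\begin{lem}\label{primitive}
Let $\Pi\subset A_J$ be a flat subgroup. Then $\lambda$ has a primitive which is symmetric on $\Pi$.
\end{lem}
\begin{proof}
The class of $\theta_\lambda$ in the polynomial ring $H^*(A_J,\FF_2)$ is a cubic form. As a function on $A_J$ it is $P_n=0$. It is therefore a sum of forms $u^2w+uw^2=\mathrm{Sq}^1(uw)$. The image of $\mathrm{Sq}^1$ dies in $H^3(A_J,\mu_4)$, so there is a primitive $\kappa$.

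We claim that the cochain $\theta_\lambda$ vanishes on $\Pi$. Consider a maximal interval $[s',t']\subset[s,t+2]$ of indices $i$ such that $\chi_i$ is non-zero on $\Pi$. By flatness, these $\chi_i$ all restrict to the same form $l$ on $\Pi$. The interval contributes $\bigl(\sum_{i=s'}^{t'-2}\lambda_i\bigr)\,l\cup l\cup l$ to $\theta_\lambda$. This is zero, by admissibility applied to a lift of an element of $\Pi$ on which $l$ is $1$. All other terms $\theta_i$ vanish on $\Pi$, which proves the claim.

So $\kappa$ is a cocycle on $\Pi$, and $\kappa(g,h)-\kappa(h,g)$ is an alternating bilinear form on $\Pi$ with values in $\mu_2$. We cancel it by adding to $\kappa$ a sum of cocycles $u\cup w$ with $u,w\in W_J$.
\end{proof}

\begin{lem}\label{oneplane}
If $J$ is short and no $\chi_i$ is zero, then $A_J$ contains at most one flat plane.
\end{lem}
\begin{proof}
Each time that $\chi_{i+1}$ lies outside the span of $\chi_s,\dots,\chi_i$, the form $\chi_i\wedge\chi_{i+1}$ is independent of the preceding ones. So these forms span a subspace of $\Lambda^2W_J$ of dimension at least $\dim W_J-1$. Their annihilator in $\Lambda^2A_J$ then has at most one non-zero element.
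\end{proof}

\subsection{Local completions}

Now let $G=G_v$, where $v$ is a finite place and $\zeta_8\in k_v$. We allow $v\mid 2$. Let $\chi$ be a sequence with a second stage, some of whose terms may be zero. Put
\[\Tt=C^2(G_v,\bar k_v^\times)/\partial C^1(G_v,\bar k_v^\times).\]
The map $\partial$ is defined on $\Tt$, with kernel $\Br(k_v)$. We write $[f]$ for the class in $\Tt$ of a cochain $f$.

Let $J$ be short. Since $-1$ is a square, the cup product is an alternating form on $W_J$, that is, an element $\omega_J\in\Lambda^2A_J$. As $\dim A_J\leq3$, this element is decomposable. Let $\Pi_J$ be the corresponding plane, with $\Pi_J=0$ if $\omega_J=0$. It is flat, because $\chi_i\cup\chi_{i+1}=0$.

\begin{lem}\label{canonical}
Let $\lambda$ be admissible and supported in a short interval $J$, and let $\kappa$ be a primitive of $\lambda$ which is symmetric on $\Pi_J$. The class $\kappa_v(\lambda)=[\kappa]\in\Tt$ depends neither on $\kappa$ nor on $J$. It is additive on admissible vectors supported in $J$.
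\end{lem}
\begin{proof}
Two choices of $\kappa$ differ by a cocycle $\gamma\in Z^2(A_J,\mu_4)$ which is symmetric on $\Pi_J$. Write $\gamma=\gamma_0+\sum u_j\cup w_j$, where $u_j,w_j\in W_J$ and $\gamma_0$ is symmetric on all of $A_J$. The class of $\gamma_0$ lies in $\mathrm{Ext}(A_J,\mu_4)$, which maps to zero in $\mathrm{Ext}(A_J,\mu_8)$. Since $\mu_8\subset k_v$, it follows that $\gamma_0$ is zero in $\Br(k_v)$. The invariant of $\sum u_j\cup w_j$ is the value of $\sum u_j\wedge w_j$ on $\omega_J$. This is zero, since $\gamma$ is symmetric on $\Pi_J$. So $[\gamma]=0$.

Let $J'\subset J$ be the smallest interval containing the support of $\lambda$. The image of $\Pi_J$ in $A_{J'}$ is either $\Pi_{J'}$ or has dimension at most one. So a choice of $\kappa$ for $J'$ inflates to a choice for $J$, which gives independence of $J$. Additivity holds because the sum of two symmetric primitives is a symmetric primitive.
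\end{proof}

\begin{prop}\label{local}
The sequence $\chi$ has a completion such that
\[\sum_i\lambda_i\,[x_i\cup\chi_{i+2}]=\kappa_v(\lambda)\]
for every admissible vector $\lambda$ supported in a short interval.
\end{prop}
\begin{proof}
Let $\Tt_i$ be the set of $t\in\Tt$ with $2t=0$ and $\partial t=\theta_i$. For any second stage it contains $[x_i\cup\chi_{i+2}]$ and $[\chi_i\cup x_{i+1}]$. It is a torsor under $\Br(k_v)[2]=\ZZ/2$.

\emph{Step 1.} We choose $t_i\in\Tt_i$ such that $\sum\lambda_it_i=\kappa_v(\lambda)$ for all $\lambda$ as in the statement. Suppose that $t_1,\dots,t_{m-1}$ have been chosen, and that the relation holds for vectors supported in $[1,m-1]$. Let $J$ be the largest short interval ending at $m$. It exists, because $[m,m]$ is short. If no admissible vector supported in $J$ has $\lambda_m=1$, choose $t_m$ arbitrarily. Otherwise pick such a vector and put
\[t_m=\kappa_v(\lambda)-\sum_{i<m}\lambda_it_i.\]
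This lies in $\Tt_m$, since $2\kappa_v(\lambda)=0$ by additivity. Any other such vector differs from $\lambda$ by an admissible vector supported in $J\setminus\{m\}$, so the relation holds for it too.

\emph{Step 2.} We note two special cases. If one of $\chi_i,\chi_{i+1},\chi_{i+2}$ is zero, then the $i$-th basis vector is admissible and has primitive $0$. So $t_i=0$.

Next suppose that $2\leq i\leq n-2$ and $\chi_{i-1}=\chi_{i+2}=z$. The vector $\lambda$ with support $J=\{i-1,i\}$ is admissible. The interval $J$ is short, and $\omega_J=0$ because any two of $z,\chi_i,\chi_{i+1}$ are neighbours in the sequence. For any $x$ with $\partial x=\chi_i\cup\chi_{i+1}$, the pointwise product $xz$ satisfies
\[\partial(xz)(g,h)=(z\cup x+x\cup z)(g,h)+\chi_i(g)\chi_{i+1}(h)z(gh).\]
The last term is a cochain on $A_J$. Applying $\partial$ shows that it is a primitive of $\lambda$. Hence
\begin{equation}\label{rotate}
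[z\cup x]+[x\cup z]=\kappa_v(\lambda)=t_{i-1}+t_i.
\end{equation}

\emph{Step 3.} For each $i$ we choose $x_i$ satisfying $(A_i)$ and
\[[\chi_{i-1}\cup x_i]=t_{i-1},\qquad [x_i\cup\chi_{i+2}]=t_i,\]
where $t_0=t_{n-1}=0$. If $\chi_i=0$ or $\chi_{i+1}=0$, then both $t_{i-1}$ and $t_i$ are zero and we take $x_i=0$. Otherwise start from any solution of $(A_i)$. The first condition is automatic if $\chi_{i-1}=0$, and the second if $\chi_{i+2}=0$. If $\chi_{i-1}=\chi_{i+2}\neq0$, the two conditions are equivalent by~\eqref{rotate}. So we need only impose conditions attached to linearly independent characters. As the cup product is perfect, we can do this by adding a character to $x_i$.

The cocycle $\chi_i\cup x_{i+1}+x_i\cup\chi_{i+2}$ now has class $2t_i=0$ in $\Br(k_v)$. Since $H^2(G_v)$ injects into $\Br(k_v)$, the equations $(B_i)$ can be solved. Lemma~\ref{extend} gives the required completion.
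\end{proof}

\subsection{The splitting variety}

Let $k$ be a number field containing $\zeta_8$, and let $\chi$ be a sequence of non-zero characters of $G_k$. We recall a construction of P\'al and Schlank~\cite{PS22}, as used in~\cite{HW23}. Embed $U$ in some $\SL_N$, let $T$ be the $\FF_2^n$-torsor over $k$ defined by $\chi$, and put
\[X=(\SL_N\times T)/U,\qquad \Gamma=U\times_{\FF_2^n}G_k.\]
Then $X$ is a homogeneous space of $\SL_N$ with geometric stabilizer $U_2$, and $\SL_{N,\bar k}\to X$ is a Galois cover with group $\Gamma$. A point of $X$ over a field $F\supset k$ determines a completion of $\chi$ over $F$, up to conjugation by $U_2$, and every completion arises from a point.

Write $\Brnr(X)$ for the Brauer group of a smooth compactification of $X$. We use the following result.

\begin{teo}\cite[Th\'eor\`eme B]{HW20}\label{HW}
Let $X$ be a homogeneous space of $\SL_N$ over a number field $k$. Assume that the geometric stabilizer is finite and has a filtration by normal subgroups, stable under the outer Galois action, with cyclic quotients. If some family in $\prod_vX(k_v)$ is orthogonal to $\Brnr(X)$ for the Brauer--Manin pairing, then $X(k)\neq\emptyset$.
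\end{teo}

It applies to our $X$, since the Galois group acts on $U_2$ through conjugation by the $2$-group $U$.

\begin{lem}\cite{Mic15}\label{bogomolov}
The group $\Brnr(X_{\bar k})$ is zero.
\end{lem}
\begin{proof}
We include the short argument. By Bogomolov's theorem~\cite{Bog87}, it suffices to split every central extension of $U_2$ by $\QQ/\ZZ$ in which commuting elements have commuting lifts. The group $U_2$ is presented by the generators $t_{ij}=1+E_{ij}$, for $j-i\geq2$, with the relations $t_{ij}^2=1$, $[t_{ij},t_{jl}]=t_{il}$, and the commutation of all other pairs.

The commutator $c_j$ of lifts of $t_{ij}$ and $t_{jl}$ commutes with both lifts, so $c_j^2=1$. For $j\neq j'$, the elements $t_{ij}t_{ij'}$ and $t_{jl}t_{j'l}$ commute, which gives $c_jc_{j'}=1$. So $c_j$ does not depend on $j$. Take it as the lift of $t_{il}$ when $l-i\geq4$, and take any lift of order two when $l-i\in\{2,3\}$. These lifts satisfy the relations.
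\end{proof}

The group $\SL_{N,\bar k}$ has trivial Picard group and only constant units. So the Hochschild--Serre spectral sequence identifies the kernel of $\Br(X)\to\Br(X_{\bar k})$ with
\[B=\ker\bigl(H^2(\Gamma,\bar k^\times)\to H^2(U_2,\bar k^\times)\bigr).\]
By Lemma~\ref{bogomolov}, $\Brnr(X)\subset B$. Evaluation at a point of $X(k_v)$ is pullback along the map $G_v\to\Gamma$ given by the associated completion.

Let $\widehat U_2=\Hom(U_2,\bar k^\times)$. It has basis the $x_i$ and $y_i$, and $G_k$ acts on it by
\begin{equation}\label{action}
g\cdot x_i=x_i,\qquad g\cdot y_i=y_i+\chi_i(g)x_{i+1}+\chi_{i+2}(g)x_i.
\end{equation}
By~\cite{HS53}, a class in $B$ is represented by a cocycle $\alpha(g,h)$ which depends on $h$ only through its image in $G_k$, and there is an exact sequence
\begin{equation}\label{edge}
\Br(k)\longrightarrow B\longrightarrow H^1(G_k,\widehat U_2),
\end{equation}
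in which $\alpha$ maps to the class of the cocycle $\beta(h)=\alpha(-,h)|_{U_2}$. The cocycle identity for $\alpha$ gives $\alpha(\delta g,h)=\alpha(g,h)+(g\cdot\beta(h))(\delta)$ for $\delta\in U_2$. So if $\rho$ and $\rho'$ are completions over $k_v$, and $z$ is the image of $\rho'\rho^{-1}$ in $U_2/U_4$, then
\begin{equation}\label{variation}
\rho'^*\alpha-\rho^*\alpha=z\cup\beta\qquad\text{in }\Br(k_v).
\end{equation}

\begin{defi}
Let $\lambda$ be admissible for $G_k$ and supported in a short interval $J$. By Lemmas~\ref{primitive} and~\ref{oneplane}, we may choose a primitive $\kappa$ of $\lambda$ which is symmetric on every flat subgroup of $A_J$. We define $\bb_\lambda\in B$ to be the class of the cocycle
\[\sum_i\lambda_i\,x_i\cup\chi_{i+2}-\kappa\ \in\ Z^2(\Gamma,\mu_4).\]
\end{defi}

The image of $\bb_\lambda$ in~\eqref{edge} is the class of $\sum\lambda_i\chi_{i+2}\,x_i$. We do not claim that $\bb_\lambda$ is unramified.

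\begin{prop}\label{brauer}
Every element of $\Brnr(X)$ is the sum of a class coming from $\Br(k)$ and finitely many classes $\bb_\lambda$.
\end{prop}
\begin{proof}
Let $\alpha\in\Brnr(X)$, and let $\beta$ be the associated cocycle. For $g\in G_k$, put $D(g)=\sum\chi_i(g)E_{i,i+1}$. We first prove the following.
\begin{itemize}
\item[$(*)$] Let $m\geq2$, and let $M=\sum c_iE_{i,i+m}$ be a matrix which commutes with $D(g)$. Then $\beta(g)$ vanishes on $\delta=1+M$.
\end{itemize}
Since $\alpha$ is unramified, it vanishes on $X(k_v)$ for almost all $v$. By Chebotarev's theorem we may choose such a place $v\nmid2$, at which $\chi$ and $\beta$ are unramified, with $\chi(\phi)=\chi(g)$ and $\beta(\phi)=\beta(g)$.

The matrix $\delta$ is a direct sum of Jordan blocks, each involving basis vectors in a single residue class modulo $m$. As $q$ is odd, such a block is conjugate to its $q$-th power by a unitriangular matrix in the same basis vectors. So there is $w\in U_2$ with $w\delta w^{-1}=\delta^q$. We obtain two completions over $k_v$ by setting
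\[\rho(\sigma)=1,\quad\rho(\phi)=1+D(g)\qquad\text{and}\qquad\rho'(\sigma)=\delta,\quad\rho'(\phi)=(1+D(g))w.\]
Now $(*)$ follows from~\eqref{variation} and~\eqref{tame}. The condition $(*)$ is unchanged if we add a coboundary to $\beta$, because $g$ fixes the image of $\delta$ in $U_2/U_4$.

If $\chi(g)=0$, then $(*)$ applies to all $E_{i,i+2}$ and $E_{i,i+3}$, so $\beta(g)=0$. Hence $\beta$ is a cocycle on the elementary abelian group $A=\chi(G_k)$. Write $\beta=\sum\beta_ix_i+\sum\beta'_iy_i$ and $\beta'_0=0$. By~\eqref{action}, the $\beta_i'$ are characters of $A$ and
\[\partial\beta_i=\chi_{i+2}\cup\beta'_i+\chi_{i-1}\cup\beta'_{i-1}\qquad\text{for }1\leq i\leq n-2.\]
The ring $H^*(A,\FF_2)$ is a domain and $\chi_{i+2}\neq0$. By induction on $i$, all $\beta_i'$ are zero. It follows that the $\beta_i$ are characters.

The matrix $E_{i,i+2}$ commutes with $D(g)$ when $\chi_{i-1}(g)=\chi_{i+2}(g)=0$. By $(*)$, $\beta_i$ is a linear combination of $\chi_{i-1}$ and $\chi_{i+2}$. The coboundary of $y_{i-1}$ is $\chi_{i-1}x_i+\chi_{i+1}x_{i-1}$. After adding such coboundaries, we may therefore assume that
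\[\beta=\sum_{i=1}^{n-2}\lambda_i\chi_{i+2}\,x_i\qquad\text{with }\lambda_i\in\FF_2.\]

Finally, let $[s,t]$ be a run of $g$. The matrix $M=\sum_{i=s}^{t-1}E_{i,i+2}$ is the square of one Jordan block of $D(g)$, so it commutes with $D(g)$. As $\chi_{t+1}(g)=0$, the condition $(*)$ reads $\sum_{i=s}^{t-2}\lambda_i=0$. Thus $\lambda$ is admissible. The result follows from Lemma~\ref{decompose} and the exactness of~\eqref{edge}.
\end{proof}

\begin{teo}\label{positive}
A number field $k$ containing $\zeta_8$ satisfies strong Massey vanishing at $2$.
\end{teo}
\begin{proof}
Let $\chi$ have a second stage. If some $\chi_j$ is zero, we take a block diagonal sum and use induction on $n$. So assume that no $\chi_j$ is zero. The infinite places of $k$ are complex. At each finite place $v$, let $\rho_v$ be the completion given by Proposition~\ref{local}.

Consider a class $\bb_\lambda$, defined by an interval $J$ and a primitive $\kappa$. For the restriction of $\chi$ to $G_v$, the vector $\lambda$ is still admissible and $J$ is still short. The local group $\Pi_J$ is a flat subgroup of the global group $A_J$, so $\kappa$ is symmetric on it. Hence the restriction of $\kappa$ represents $\kappa_v(\lambda)$, and
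\[\rho_v^*\bb_\lambda=\sum_i\lambda_i[x_i\cup\chi_{i+2}]-\kappa_v(\lambda)=0.\]
By Proposition~\ref{brauer} and reciprocity, a family of local points which induces the $\rho_v$ is orthogonal to $\Brnr(X)$. Theorem~\ref{HW} gives a point of $X(k)$, and so a completion of $\chi$.
\end{proof}

\section{Function fields}\label{sec:function}

In this section $p$ is again arbitrary. We give a criterion for a sequence $(a,a,b,c)$ to have no third stage, apply it to a rational function field, and then treat general function fields.

\subsection{Transport of $d_2$ through a crossing}

For a prime element $f$ of a regular local ring, we write $v_f$ for the associated valuation.

\begin{lem}\label{crossing}
Let $\Oo$ be a regular local ring of dimension two containing $1/p$ and $\zeta_p$, with regular parameters $s,t$ and fraction field $L$. Suppose that $\xi,\eta\in L^\times$ satisfy
\[(s)\cup(\eta)=0\qquad\text{and}\qquad(s)\cup(\xi)+(\eta)\cup(t)=0.\]
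Then $v_s(\eta)+v_t(\xi)\equiv0\bmod p$.
\end{lem}
\begin{proof}
Let $f$ be a prime element not associated to $s$ or $t$. Taking residues at $f$, we find that $s^{v_f(\eta)}$ and $s^{v_f(\xi)}t^{-v_f(\eta)}$ are $p$-th powers in the fraction field of $\Oo/f$. If $p\nmid v_f(\eta)$, then $s$ is a $p$-th power there. If $p\mid v_f(\eta)$, then $s^{v_f(\xi)}$ is one. In both cases, applying the order function of the one-dimensional local domain $\Oo/f$ gives
\[v_f(\xi)\cdot\mathrm{length}\,\Oo/(s,f)\equiv0\bmod p.\]
Write $\xi=s^{v_s(\xi)}\xi_0$. Factoring $\xi_0$ into primes, we deduce that its image in the fraction field of $\Oo/s$ has valuation congruent to $v_t(\xi)$. The residue of the second relation at $s$ says that $\pm\xi_0t^{v_s(\eta)}$ is a $p$-th power in this field. Taking valuations gives the result.
\end{proof}

\begin{prop}\label{cycle}
Let $a,b,c$ be characters of $G_F$. Let $L/F$ be a finite Galois extension containing $\zeta_p$ over which $b$ is zero, and let $\tau\in G_F$ fix $\zeta_p$ and satisfy $b(\tau)\neq0$. Suppose that, for $j=1,2$, there is a regular local ring $\Oo_j$ of dimension two, containing $1/p$, with fraction field $L$ and regular parameters $s_j,t_j$, such that
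\[a|_L=(s_j),\qquad c|_L=(t_j),\qquad v_{t_2}=v_{t_1},\qquad v_{s_2}=v_{s_1}\circ\tau^{-1}.\]
Then $(a,a,b,c)$ has no third stage.
\end{prop}
\begin{proof}
Suppose that it has one. On $G_L$, the cochains $x_2$ and $x_3$ are characters, say $x_2=(\eta)$ and $x_3=(\xi)$. The equations $(B_1)$ and $(B_2)$ become the hypotheses of Lemma~\ref{crossing}, for both rings. Hence
\[v_{s_1}(\eta)\equiv-v_{t_1}(\xi)\equiv v_{s_2}(\eta)=v_{s_1}(\tau^{-1}\eta)\mod p.\]
On the other hand, Lemma~\ref{identities}(1) gives $(\tau^{-1}\eta)=(\eta)-b(\tau)(s_1)$. So $v_{s_1}(\tau^{-1}\eta)\equiv v_{s_1}(\eta)-b(\tau)$, which is a contradiction.
\end{proof}

\begin{example}
Let $k$ contain $\zeta_p$, and also $\sqrt{-1}$ if $p=2$. Over $F=k(X,Y)$, take
\[a=(1-X),\qquad b=(X),\qquad c=(Y^p-X).\]
Let $L=k(Z,Y)$ with $Z^p=X$. Both $1-X$ and $Y^p-X$ are norms from $L$, and $a\cup a=0$. So $(a,a,b,c)$ has a second stage. The line $Y=Z$ crosses the conjugate lines $Z=1$ and $Z=\zeta_p$ at the points $(1,1)$ and $(\zeta_p,\zeta_p)$. At both points, $1-X$ and $Y^p-X$ are regular parameters. By Proposition~\ref{cycle} there is no third stage, so $\langle a,a,b,c\rangle$ is not defined.
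\end{example}

\subsection{General function fields}

\begin{teo}\label{functionfields}
Let $F$ be a finitely generated extension of a field $k$ of characteristic zero. Suppose that its transcendence degree is at least two, or that it is one and $k$ is a number field. For every prime $p$, there are characters $a,b,c$ of $G_F$ such that $(a,a,b,c)$ has a second stage but no third stage.
\end{teo}
\begin{proof}
We can write $F=K(C)$, where $C$ is a smooth projective geometrically connected curve, and $K$ is either a number field or a function field in one variable over some field. In particular $K$ is Hilbertian. Let $K'=K(\mu_{2p})$. Infinitely many places of $K$ split completely in $K'$. Choose one, $\nu$, with residue characteristic different from $p$, at which $C$ has a smooth projective model $\mathcal C$. Fix an extension $\nu'$ of $\nu$ to $K'$.

\emph{The character $a$.} Choose $\pi\in K'$ of valuation one at $\nu'$ and zero at the other extensions of $\nu$. Put $a=\cores_{K'/K}(\pi)$. Then $a|_{K'}=(s)$ for a uniformizer $s$ of $\nu'$. We have $a\cup a=0$. This is automatic for odd $p$, and for $p=2$ it holds because $(\pi)$, and so $a$, lifts to $\ZZ/4$.

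\emph{The character $b$.} Let $K''=K'(s^{1/p})$, an abelian extension of $K$. Choose a non-constant $X\in F$ which is regular at two closed points $P\neq Q$ of the special fibre of $\mathcal C$. Choose a primitive element $\vartheta$ of $K''/K$ with positive valuation at all places above $\nu$, such that $X:C\to\mathbb P^1$ is unramified over $-1/\vartheta$. Put
\[b=\cores_{FK''/F}(1+\vartheta X).\]
The projection formula gives $a\cup b=0$. Over $F\bar K$, the character $b$ is ramified where $X=-1/\vartheta$, since the conjugates of $\vartheta$ are distinct. So $b$ cuts out an extension $L$ of $FK'$ of degree $p$, which is Galois over $F$ and has constant field $K'$. Fix $\tau\in G_{FK'}$ with $b(\tau)=1$.

Let $\Oo^h$ be the henselization of $\mathcal C$ at $P$, at $Q$, or at the generic point of the special fibre. In the normalization of $\Oo^h\otimes K''$ over $\Oo^h$, the element $1+\vartheta X$ is congruent to $1$ modulo every maximal ideal, so it is a $p$-th power. Hence $b$ is zero over the fraction field of $\Oo^h$, and $L/F$ splits completely there.

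Let $R$ be the normalization in $L$ of the semi-local ring of $\mathcal C$ at $P$ and $Q$. By what we have just seen, $R$ is \'etale over that ring, and each component of its special fibre contains exactly one point above $P$ and one above $Q$. The group $\Gal(L/F)$ acts freely on these points. Choose a component $D$ lying over $\nu'$. Let $\tilde P\in D$ be the point above $P$, and let $\tilde Q\in\tau D$ be the point above $Q$. Then $s$ is a local equation for $D$ at $\tilde P$ and for $\tau D$ at $\tilde Q$.

\emph{The character $c$.} By the Chinese remainder theorem, choose $f\in R$ such that $s,f$ are regular parameters at $\tilde P$ and $\tilde Q$, and $f$ is a unit at the other closed points. Then $f$ is transcendental over $K$. For $e$ in a Hilbert subset of $K$, the function $f-e$ has only one zero $w$ among the places of $L/K$. We can arrange that $\nu(e)>0$. Indeed, if $\varpi\in K$ is a uniformizer of $\nu$, there is $e_0$ such that both $\varpi e_0$ and $\varpi/e_0$ lie in the Hilbert subset, and one of them has positive valuation. Replacing $f$ by $f-e$ preserves its properties. The valuations defined by $f$ at $\tilde P$ and at $\tilde Q$ are trivial on $K$, so both are now equal to $w$.

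Put $c=\cores_{L/F}(f)$, so that $b\cup c=0$. The conjugates of $f$ by non-trivial elements of $\Gal(L/F)$ are units at $\tilde P$ and $\tilde Q$. Hence $c|_L=(t)$, where $t/f$ is a unit at both points. Thus $(a,a,b,c)$ has a second stage, and Proposition~\ref{cycle} applies to the local rings of $R$ at $\tilde P$ and $\tilde Q$.
\end{proof}

\begin{cor}\label{formal}
Let $F$ be a finitely generated extension of an algebraically closed field of characteristic zero. The differential graded algebra $C^*(G_F,\FF_p)$ is formal if and only if the transcendence degree is at most one.
\end{cor}
\begin{proof}
In a formal algebra, a fourfold product whose neighbouring cup products vanish is defined~\cite[Lemma 2.3]{MS23}. So Theorem~\ref{functionfields} excludes transcendence degree at least two. In the remaining cases $H^j(G_F)=0$ for $j\geq2$, by Tsen's theorem. The higher operations of a strictly unital minimal $A_\infty$-model then vanish for degree reasons.
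\end{proof}

\subsection{The classification}

\begin{teo}\label{main}
Let $F$ be a finitely generated field of characteristic zero and let $p$ be a prime. The following are equivalent.
\begin{enumerate}
\item The field $F$ satisfies strong Massey vanishing at $p$.
\item Every sequence of at most six characters of $G_F$ which has a second stage has a third stage.
\item The field $F$ is a number field, and either $p$ is odd and $\zeta_p\notin F$, or $p=2$ and $\zeta_8\in F$.
\end{enumerate}
\end{teo}
\begin{proof}
Clearly (1) implies (2). Theorems~\ref{odd}, \ref{two} and~\ref{functionfields} show that (2) implies (3). For $p=2$, (3) implies (1) by Theorem~\ref{positive}. For odd $p$ this implication is~\cite[Theorem 1]{MMRT}, which states that a number field not containing $\zeta_p$ satisfies strong Massey vanishing at $p$ for all $n\geq3$.
\end{proof}

\appendix
\section{List of notation}

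\begin{itemize}
\item $U$ is the unitriangular group of size $n+1$, and $U_m$ is the $m$-th term of its lower central series.
\item $x_i$ and $y_i$ are the entries in positions $(i,i+2)$ and $(i,i+3)$, that is, the components of $d_2$ and $d_3$. They satisfy $(A_i)$ and $(B_i)$.
\item $\sigma$ and $\phi$ are a tame inertia generator and a Frobenius element at a place $v\nmid p$.
\item $W_J$ is the span of the characters attached to an interval $J$, and $A_J$ is its dual.
\item $\theta_\lambda$ is the $3$-cocycle attached to an admissible vector $\lambda$, and $\kappa_v(\lambda)\in\Tt$ is the class of its normalized local primitive. See Lemma~\ref{canonical}.
\item $\bb_\lambda$ is the class on the splitting variety attached to $\lambda$. See Proposition~\ref{brauer}.
\end{itemize}

\end{document}
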